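\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\title{Classification and existence of positive type II blowup solutions
to the semilinear heat equation with double power nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study nonnegative radial solutions of $u_t=\Delta u+u^p-u^q$ in $\R^n$, where $n\ge3$, $p=\frac{n+2}{n-2}$ and $1\le q<p$. Without the absorption term, such solutions blow up only at the ODE rate. We show that for $q>\max\{1,p-1\}$ the absorption produces type II blowup, and we classify it. Every type II solution is a tower of positive bubbles standing on zero or on the ODE solution, and all its scales obey explicit universal laws. Towers of both kinds and of every height exist. If $q=1$ or $q<p-1$, the blowup is always of type I.
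\end{abstract}

\tableofcontents

\section{Introduction}
This paper deals with nonnegative solutions of
\begin{equation}\label{eq}
u_t=\Delta u+u^p-u^q\quad\text{in }\R^n\times(0,T),\qquad u|_{t=0}=u_0\in C_0(\R^n),
\end{equation}
where
\[
n\ge3,\qquad p=\tfrac{n+2}{n-2},\qquad 1\le q<p,
\]
and $C_0$ denotes the continuous functions vanishing at infinity. Suppose that the maximal existence time $T$ is finite. The blowup is of \emph{type I} if $(T-t)^{\frac1{p-1}}\|u(t)\|_\infty$ stays bounded, and of \emph{type II} otherwise.

Our starting point is the work of Harada \cite{H}. Motivated by a result of Le Coz, Martel and Rapha\"el \cite{LMR} on the double power Schr\"odinger equation, he asked how blowup depends on the lower power $q$. For $n=5$ and $0<q<1$ he constructed sign-changing type II solutions, each with one bubble. He left open what happens as $q$ approaches $p$ \cite[Remark 2.5]{H}.

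Let us recall the theory for the single power equation
\begin{equation}\label{pure}
u_t=\Delta u+|u|^{p-1}u,\qquad p=\tfrac{n+2}{n-2}.
\end{equation}
Filippas, Herrero and Vel\'azquez \cite{FHV} predicted sign-changing type II solutions for $3\le n\le6$, and these were constructed in \cite{S,DMW5,DMWZZ,H6}. Nonnegative radial solutions blow up only with type I \cite{MM}. For $n\ge7$, Wang and Wei \cite{WW} excluded type II blowup for all nonnegative solutions, and Miura, Takahashi and Zhou \cite{MTZ} have now excluded it for all solutions. Towers of bubbles with alternating signs form in infinite time when $n\ge6$ \cite{DMWt,JK}. In finite time, however, a radial $\dot H^1$-bounded solution develops no bubble if $n\ge6$ \cite{KM,JK} and at most one if $n\le5$ \cite{K}.

An absorption term makes solutions smaller, so one might expect \eqref{eq} to be at least as tame as \eqref{pure}. But the absorption also adds to the energy of a bubble a positive term which decreases as the bubble shrinks. It therefore favors concentration, and it competes with the repulsion between concentric positive bubbles. We determine when this produces type II blowup, find all the resulting rates, and show that each rate is attained.

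\section{Main result}
Put
\[
m=\tfrac{n-2}2=\tfrac2{p-1},\qquad \beta=m(p-q),\qquad \theta=q+1-p,\qquad \kappa=(p-1)^{-\frac1{p-1}}.
\]
We call the absorption \emph{strong} if $q>\max\{1,p-1\}$, and \emph{weak} if $q=1$ or $q<p-1$. In the strong case $0<\theta<1$ and $\beta<\min\{2,m\}$. The only exponent that is neither strong nor weak is $q=p-1$ with $n\le5$. It is excluded throughout.

With $r=|x|$, let
\[
Q=\bigl(1+\tfrac{r^2}{n(n-2)}\bigr)^{-m},\qquad Q_\la=\la^{-m}Q(\cdot/\la),\qquad \Lambda=m+r\pa_r.
\]
Then $Q\sim c_Qr^{-2m}$ at infinity, where $c_Q=(n(n-2))^m$. Define
\[
{\sf A}=\int_0^\infty(\Lambda Q)^2r^{n-1}dr,\quad
{\sf B}=\frac\beta{q+1}\int_0^\infty Q^{q+1}r^{n-1}dr,\quad
{\sf C}=2m^2c_Q,\quad {\sf K}=\frac{\sf B}{\sf C}.
\]
We use ${\sf A}$ only for $n\ge5$, and ${\sf B},{\sf K}$ only in the strong case. The relations $X\sim Y$, $X\ll Y$ and $X\asymp Y$ mean that $X/Y$ tends to $1$, tends to $0$, and stays between positive constants, respectively.

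\begin{thm}\label{T1}
Let $u$ be a nonnegative radial solution of \eqref{eq} which blows up at $T<\infty$. There are an integer $k\ge0$ and $\iota\in\{0,1\}$ such that the following hold as $t\to T$.
\begin{enumerate}[\rm(i)]
\item $(T-t)^{\frac1{p-1}}u(z\sqrt{T-t},t)\to\iota\kappa$ locally uniformly in $z\ne0$.
\item The blowup is of type II if and only if $k\ge1$. If the absorption is weak, then $k=0$.
\item If $k\ge1$, there are continuous scales $\la_k(t)\ll\dots\ll\la_1(t)\ll\sqrt{T-t}$ such that, with $b(t)=u|_{r=\sqrt{T-t}}$,
\[
u(x,t)=(1+o(1))\Bigl(\sum_{j=1}^kQ_{\la_j(t)}(x)+b(t)\Bigr)\qquad\text{for }|x|\ll\sqrt{T-t}.
\]
The heights $M_j=\la_j^{-m}$ satisfy $\|u(t)\|_\infty\sim M_k$ and
\[
{\sf K}M_j^\theta\sim M_{j-1}\qquad(2\le j\le k).
\]
\item If $k\ge1$, the first height satisfies
\begin{align*}
{\sf K}M_1^\theta&\sim\kappa(T-t)^{-\frac1{p-1}}&&\text{if }n\le5,\ \iota=1,\\
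M_1^{q-3}&\sim\frac{\sqrt3\,{\sf a}\,\Gamma(\frac12-{\sf a})}{{\sf K}\,\Gamma(1-{\sf a})}(T-t)^{-\frac12},\quad{\sf a}=\frac1{2(q-3)},&&\text{if }n=3,\ \iota=0,\\
M_1^{q-1}&\sim\frac{q(q+1)}{q-1}\,\frac{|\log(T-t)|}{T-t}&&\text{if }n=4,\ \iota=0,\\
M_1^{q-1}&\sim\frac{\sf A}{\sf B}\Bigl(\frac1{m(q-1)}+{\sf d}\Bigr)\frac1{T-t}&&\text{otherwise}.
\end{align*}
Here ${\sf d}=\frac54$ if $(n,\iota)=(6,1)$, and ${\sf d}=0$ in all other cases.
\end{enumerate}
\end{thm}

\begin{thm}\label{T2}
Let $n\ge3$ and $\max\{1,p-1\}<q<p$. For every $k\ge1$ and $\iota\in\{0,1\}$, there is a positive, smooth, radially nonincreasing solution of \eqref{eq} which blows up in finite time as in Theorem \ref{T1} with this pair $(k,\iota)$.
\end{thm}

\begin{rem}
For $n=5$ and $\frac43<q<\frac73$, the type II rates of nonnegative radial solutions are thus exactly
\[
(T-t)^{-\frac1{(q-1)\theta^{k-1}}}\quad\text{and}\quad(T-t)^{-\frac1{(p-1)\theta^k}}\qquad(k\ge1).
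\]
For $n\ge6$ and $1<q<p$ they are exactly those of the first family. Each exponent tends to $\frac1{p-1}$ as $q\to p$. This answers the question in \cite[Remark 2.5]{H} for nonnegative radial solutions.
\end{rem}

\begin{rem}
Theorem \ref{T2} shows that the type I theorems of \cite{MM,WW,MTZ} do not survive a lower order absorption. We are not aware of a published construction of finite time bubble towers for a semilinear heat equation. Positive towers for elliptic equations are known; see \cite{DDM,Ca}.
\end{rem}

\begin{rem}\label{thr}
Type II blowup already arises from very simple data. Let the absorption be strong, and let $c^*$ be the supremum of those $c$ for which the solution with $u_0=c(1-|x|^2)_+$ decays to zero. Then the solution with $c=c^*$ blows up in finite time with type II (Section \ref{family}).
\end{rem}

We now outline the proofs. The central estimate is
\begin{equation}\label{harnack}
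|u_t|\le\frac{C_K}{T-t}\,u\qquad\text{for }r\le K\sqrt{T-t},\ t\text{ near }T,
\end{equation}
for every $K>0$. It says that no bubble, however small, moves faster than the selfsimilar time scale. Under a bound of this kind the equation is an ODE in $r$ at each time, and the Pohozaev identity gives a law for each bubble (Section \ref{form}). This step follows the elliptic blowup analysis of Schoen and Li; see \cite{Li}. In Section \ref{inner} we prove \eqref{harnack} by applying these laws at the fastest time scale present in the solution, which we select by the doubling method of \cite{PQS}. Theorem \ref{T1} follows in Section \ref{ss}.

The proof of Theorem \ref{T2} in Section \ref{constr} uses no approximate solution. A topological argument, in the spirit of Brunovsk\'y and Fiedler \cite{BF}, makes $2k+\iota$ intersections with a tall steady state reach the origin simultaneously. We let the height of the steady state tend to infinity and identify the limit by Theorem \ref{T1}. The idea of labelling type II solutions by vanishing intersections comes from the supercritical theory \cite{Ma,Mi}.

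\section{Preliminary}
We write $f(u)=u^p-u^q$, $F(u)=\int_0^uf$ and $\av gr=\int_0^rg(s)s^{n-1}ds$. The heat kernel is denoted by $G$.

\subsection{Known results}
\begin{enumerate}[(K1)]
\item The only bounded nonnegative solutions of $\Delta w-\frac12\Lambda w+w^p=0$ in $\R^n$ are $0$ and $\kappa$ \cite{GK1}.
\item The equation $U_t=U_{xx}+U^p$ has no bounded positive solution on $\R\times\R$ \cite{PQ}.
\item Every nonnegative ancient solution of the heat equation on Euclidean space has the form $h=\int e^{x\cdot\xi+t|\xi|^2}d\mu(\xi)$ with $\mu\ge0$ \cite{LZ}. Hence $h$ is constant if for every $\epsilon>0$ there is a $t$ with $h(x,t)=O(e^{\epsilon|x|})$.
\item Let $W$ be a bounded radial solution of $W_t=\Delta W+c(r,t)W$ with $c$ bounded, and let $W\ne0$ on the lateral boundary, if there is one. The number of sign changes in $r$ is nonincreasing. In a ball, the number of zeros is finite after the initial time, is nonincreasing, and drops whenever there is a multiple zero. A zero at $r=0$ counts as multiple \cite{A,CP}.
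\item A bounded solution of $W_t=\Delta W+cW$ outside a ball, with $c$ bounded, vanishes identically if it vanishes at the final time \cite{ESS}.
\end{enumerate}

\subsection{Identities and basic estimates}
Here $u$ is any nonnegative radial solution on $\R^n\times(0,T)$. Multiplication by $\Lambda u$ gives the Pohozaev identity
\begin{gather}
P(r,t):=\av{u_t\Lambda u}r=H(r,t)+\tfrac\beta{q+1}\av{u^{q+1}}r,\label{poh}\\
H=\tfrac12r^nu_r^2+mr^{n-1}uu_r+r^nF(u).\notag
\end{gather}
For $u=cr^{-2m}+b$, the quadratic part of $H$ equals $-2m^2cb$.

\begin{lem}\label{univ}
Let $d=\min\{1,r,\sqrt t,\sqrt{T-t}\}$. Then $u+d|u_r|\le C(n,q)d^{-m}$.
\end{lem}
\begin{proof}
If the bound for $u$ fails, the doubling lemma of \cite{PQS} gives solutions and points at which $\mu:=u^{-1/m}\ll d$, and around which $u\le2^m\mu^{-m}$ on parabolic cylinders of radius $\gg\mu$. Since $\mu\ll\min\{1,r\}$, rescaling by $\mu$ produces a solution excluded by (K2). Interior estimates give the bound for $u_r$.
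\end{proof}

Following \cite{GK2}, for $x_0\in\R^n$ and finite $T'\le T$ we put
\[
w(z,s)=(T'-t)^{\frac m2}u(x_0+z\sqrt{T'-t},t),\qquad s=-\log(T'-t),\qquad\varrho=e^{-|z|^2/4},
\]
\[
E_{x_0}(s)=\int\Bigl(\frac{|\nabla w|^2}2+\frac{mw^2}4-\frac{w^{p+1}}{p+1}+e^{-\beta s/2}\frac{w^{q+1}}{q+1}\Bigr)\varrho\,dz.
\]
\begin{lem}\label{energy}
The function $E=E_{x_0}$ is nonnegative, and
\[
E'\le-\int w_s^2\varrho,\qquad\int w^2\varrho\le CE^{\frac2{p+1}},\qquad
\int_s^{s+1}\!\!\int(|\nabla w|^2+w^{p+1})\varrho\le C(1+E(s)).
\]
\end{lem}
\begin{proof}
Differentiation gives the first inequality. Since $q\ge1$, we also have
\[
\frac12\frac d{ds}\int w^2\varrho\ge-(q+1)E+\frac{p-q}{p+1}\int w^{p+1}\varrho.
\]
As $w$ exists for all large $s$, Jensen's inequality and the monotonicity of $E$ force $c(\int w^2\varrho)^{(p+1)/2}\le E$. Integrating the last display and using the definition of $E$, we get the third bound.
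\end{proof}

Note that $u_t^2\,dxdt=(w_s+\frac12\Lambda w)^2dzds$. Taking $x_0=0$ and $T'=t+2d^2\le T$, we obtain
\begin{equation}\label{morrey}
\int_t^{t+d^2}\!\!\int_{B_d}(u_t^2+d^{-2}u^{p+1})\le C.
\end{equation}
If $T<\infty$, this holds for $t\ge T/2$ with $C$ depending on $u$. For finite energy data it holds for all $t\ge0$. In that case $C$ depends only on a bound for $\|\nabla u_0\|_2+\|u_0\|_{q+1}$, because by the Sobolev inequality this quantity controls the initial value of $E$ for every $T'$.

Now take $T'=T<\infty$. Lemma \ref{univ} gives $|\Lambda w|\le C|z|^{-m}$ for $|z|\le1$, and therefore
\begin{equation}\label{diss}
\int_{t-d^2}^{t+d^2}\!\!\int_{B_d}u_t^2\to0\qquad\text{if }t\to T\text{ and }d\ll\sqrt{T-t}.
\end{equation}
The analogues of \eqref{morrey} and \eqref{diss} for \eqref{pure} appear in \cite[Section 2]{MTZ}. The next lemma is a quantitative form of the nondegeneracy theorem of \cite{GK3}.

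\begin{lem}\label{small}
Let $\epsilon>0$ be small. If $u\le\epsilon(T-t)^{-m/2}$ in $B_\rho(x_0)\times[T-\rho^2,T)$, then $u(x_0,t)\le C\epsilon\rho^{-m}$ on $[T-\rho^2,T)$.
\end{lem}
\begin{proof}
For small $c=c(n)>0$, the function
\[
2^{m/2}\epsilon\bigl(T-t+c\rho^{-2}(\rho^2-|x-x_0|^2)^2\bigr)^{-m/2}
\]
is a supersolution, and it dominates $u$ on the parabolic boundary.
\end{proof}

\subsection{Two monotonicity properties}
\begin{lem}\label{mono}
Let $u$ be as in Theorem \ref{T1}.
\begin{enumerate}[\rm(i)]
\item $u(0,t)$ is monotone for $t$ near $T$.
\item $u\ge c>0$ and $u_r\le Cu/\sqrt{T-t}$ in $B_1\times[T/2,T)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) By (K4) applied to $u_t$, it suffices to find $r_0>0$ with $u_t(r_0,t)\ne0$ for $t$ near $T$. Take $T'=T$ and $x_0\ne0$. By Lemmas \ref{univ}, \ref{energy} and (K1), $w(\cdot,s)$ tends to $0$ or $\kappa$ in $C^2_{\rm loc}$. If the limit is $\kappa$ for some $x_0$, then $u_t(x_0,t)>0$ near $T$, and we are done.

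Suppose that the limit is always $0$. Then $\int_s^{s+1}E_{x_0}\to0$. Indeed, in the region $r\ge\sqrt{T-t}$ we use Lemma \ref{univ} and dominated convergence. In the region $r<\sqrt{T-t}$ the weight tends to zero, and we use Lemma \ref{energy} with center $0$.

For fixed $s$, $E_{x_0}(s)$ is continuous in $x_0$ and tends to $0$ as $|x_0|\to\infty$. By Dini's theorem, $E_{x_0}(s)\to0$ uniformly in $|x_0|\ge1$. Lemmas \ref{univ} and \ref{energy} give $(T-t)^{m/2}u\to0$ uniformly in $r\ge1$, so $u$ is bounded in $r\ge2$ by Lemma \ref{small}. Thus $u_t$ is bounded and continuous on $\{r\ge3\}\times[T/2,T]$. If $u_t(\cdot,T)$ vanished for $r\ge3$, then (K5) and spatial analyticity would give $u_t\equiv0$. Hence $r_0$ exists.

(ii) The lower bound follows from $u\ge e^{-t}e^{t\Delta}\min\{u_0,1\}$. We claim that for each $c_0>0$ there is $\eta>0$ such that
\begin{equation}\label{neg}
u_r<0\quad\text{if}\quad T-t<\eta,\quad r<\eta\sqrt{T-t},\quad r^mu\ge c_0.
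\end{equation}
Otherwise we rescale by $r$ and use Lemma \ref{univ} and \eqref{diss}. The limit is a positive radial solution of $\Delta U+U^p=0$ in $\R^n\setminus\{0\}$ with $U_r(1)\ge0$. Then $r^{n-1}U_r\ge c>0$ near $0$, which contradicts $U>0$.

The function $g=\sqrt{T-t}\,u_r/(1+u)$ vanishes at $r=0$ and at infinity. At a point where it first attains a large positive value, its equation gives
\[
\frac{n-1}{r^2}+\frac1{2(T-t)}\le f'(u)-\frac{f(u)}{1+u}\le pu^{p-1}.
\]
At this point $u\ge c(T-t)^{-m/2}$, and $r\ge\eta\sqrt{T-t}$ by \eqref{neg}. Lemma \ref{univ} then bounds $g$ there. So $g$ is bounded above.
\end{proof}

\section{Formal derivation of blowup speed}
This section serves only as motivation. Let $n\ge5$, and consider a bubble on a flat background, $u\approx Q_{\la(t)}+b$. We evaluate \eqref{poh} where $Q_\la\approx b$ and get
\[
{\sf A}\la\dot\la={\sf C}b\la^m-{\sf B}\la^\beta.
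\]
The background widens the bubble, and the absorption narrows it. For $b>0$, the absorption dominates at small scales when $\beta<m$. It closes the bubble in finite time when also $\beta<2$. These two conditions define the strong case, and they give $\la^{-m}\asymp(T-t)^{-1/(q-1)}$.

There is also an unstable equilibrium, $b={\sf K}\la^{-m\theta}$. A very small bubble can survive until time $T$ only by staying near this equilibrium while $b$ grows. Taking for $b$ the height of the next bubble, or of the ODE solution, we obtain the remaining power laws.

\section{Formulation}\label{form}
\subsection{Setting}
Consider positive radial solutions $u_\nu$ of \eqref{eq}, times $t_\nu$ and lengths $L=L_\nu\to0$. We rescale, and omit the index $\nu$:
\[
u(x,\tau)=L^mu_\nu(Lx,t_\nu+L^2\tau),\qquad u_\tau=\Delta u+u^p-\ve u^q,\qquad\ve=L^\beta.
\]
Identity \eqref{poh} holds with a factor $\ve$ in the terms containing $u^{q+1}$. The time intervals are assumed to exhaust $(-\infty,\tau_*)$, where $\tau_*\in\{1,\infty\}$. We pass to subsequences freely. \emph{All estimates and limits are locally uniform in $\tau$.} Our assumptions are as follows.
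\begin{enumerate}[({A}1)]
\item $|u_\tau|\lesssim u$ in $B_2$, and $\int_{B_2}u^{p+1}\lesssim1$.
\item $u_r\le(C(\tau_*-\tau)^{-1/2}+o(1))u$ on each fixed ball, with $C$ independent of the ball and of $\tau$.
\item If the absorption is weak, $u\gtrsim L^m$ in $B_1$.
\end{enumerate}
By (A1) and (A2), $r^mu\lesssim1$ in $B_2$. Put $b=u|_{r=1,\tau=0}$ and $b_\infty=\lim b<\infty$.

\subsection{Decomposition into bubbles}
\begin{lem}\label{dec}
There are $k\ge0$, scales $\la_k\ll\dots\ll\la_1\ll\la_0:=1$ and positive locally Lipschitz functions $\ell_j(\tau)$, with $\ell_j(0)=1$, such that the following hold. Let $\gamma=\lim\la_1^m/b<\infty$, with $\gamma=0$ if $k=0$.
\begin{enumerate}[\rm(i)]
\item $u\asymp b+\sum_{j=1}^kQ_{\la_j}$ and $r|u_r|\lesssim u$ in $B_1$.
\item $\la_j^mu(\la_j\cdot,\tau)\to Q_{\ell_j(\tau)}$ in $C^2_{\rm loc}(\R^n\setminus\{0\})$, and in $C^2_{\rm loc}(\R^n)$ if $j=k$.
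\item $u/b\to h>0$ smoothly away from $r=0$. If $\gamma=0$, then $h$ is smooth at $r=0$. If $b_\infty=0$, there is a constant $h_\infty\ge0$ such that
\begin{equation}\label{rep}
h(x,\tau)=h_\infty+\gamma\|Q\|_p^p\int_0^\infty G(x,s)\ell_1(\tau-s)^mds.
\end{equation}
\item For $j\ge2$ let $(b_j,g_j)=(\la_{j-1}^{-m},\ell_{j-1}^{-m})$. Let $b_1=b$, and let $g_1=h(0,\cdot)$ if $\gamma=0$ and $g_1=1$ if $\gamma>0$. For $\la_j\ll r\ll\la_{j-1}$,
\[
u=c_Q(\la_j\ell_j)^mr^{-2m}+b_jg_j+o(u).
\]
The remainder stays $o(u)$ after one or two applications of $r\pa_r$.
\end{enumerate}
\end{lem}
\begin{proof}
For fixed $\tau$, the function $v=r^mu$ of $\xi=\log r$ satisfies
\[
v''=(m^2+\chi)v,\qquad\chi=-v^{p-1}+r^2u_\tau/u+\ve r^\beta v^{q-1}=-v^{p-1}+O(e^{\beta\xi}).
\]
Since $v>0$ and $\chi$ is bounded, $|v'|\lesssim v$. Any limit of translates $v(\xi_\nu+\cdot)$ with $\xi_\nu\to-\infty$ is a nonnegative solution of $v''=m^2v-v^p$ in $L^{p+1}(\R)$. It is therefore $0$ or a translate of $r^mQ$. At $\tau=0$ we extract nonzero limits, at positions $\log\la_j$, until none remains. By (A1) this takes finitely many steps. Since $u(\cdot,\tau)\asymp u(\cdot,0)$, the same positions serve for all $\tau$. The Arzel\`a--Ascoli theorem gives (ii) away from the origin.

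Remove from $(-\infty,0]$ the $K$-neighborhoods of $\log\la_0,\dots,\log\la_k$. Let $[\xi_-,\xi_+]$ be a remaining interval, which we call a neck. On it $v$ is small, once $K$ and then $\nu$ are large. Hence $v''\ge m^2v/4$, and $v$ decays exponentially away from the endpoints. It follows that $\eta=\int_{\xi_-}^{\xi_+}|\chi|$ is small. The Green function of $-\pa_\xi^2+m^2$ now gives
\begin{equation}\label{neck}
v=(1+O(\eta)+o(1))\bigl(v(\xi_-)e^{-m(\xi-\xi_-)}+v(\xi_+)e^{-m(\xi_+-\xi)}\bigr).
\end{equation}
The first term is absent if $\xi_-=-\infty$. This proves (i), and so completes (ii). Letting $K\to\infty$ gives (iv), once (iii) is known. The derivative statement follows from the ODE.

By (i) and (A2), $u/b$ is locally bounded away from $r=0$. Its limit solves
\[
h_\tau-\Delta h=b_\infty^{p-1}h^p+\gamma\|Q\|_p^p\,\ell_1^m\delta_0,
\]
and $b_\infty\gamma=0$. If $b_\infty=0$, then $h$ dominates the potential in \eqref{rep}. The difference is a nonnegative ancient solution of the heat equation, and it is constant by (A2) and (K3).
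\end{proof}

\subsection{Derivation of equations for the scales}
For $1\le j\le k$ put
\[
R_j=\min\{1,(\la_j^m/b_j)^{\frac1{2m}}\},\qquad I_j=\av{(\Lambda Q_{\la_j})^2}{R_j},\qquad\sigma_j=b_j\la_j^m,\qquad\alpha_j=\ve\la_j^\beta.
\]
In the weak case we set $\alpha_j=0$ instead, and drop all terms containing it. We have $\sigma_j\asymp(\la_j/R_j)^{2m}\to0$ and
\[
I_j\asymp\la_jR_j\ \ (n=3),\qquad I_j\asymp\la_j^2\log\tfrac{R_j}{\la_j}\ \ (n=4),\qquad I_j\sim{\sf A}\la_j^2\ \ (n\ge5).
\]
Consequently
\begin{equation}\label{sizes}
\sigma_jR_j^2\asymp I_j\quad(n=3),\qquad\sigma_jR_j^2\ll I_j\quad(n\ge4).
\end{equation}
We call the $j$th bubble \emph{locked} if $\sigma_j/I_j\to\infty$, and \emph{free} if $\sigma_j/I_j$ is bounded. A locked bubble has $R_j\to0$, and for $n=3$ the converse holds. If $n\le6$ and $j\ge2$, then $\sigma_j/I_j\gtrsim\la_{j-1}^{-2}$. So for $n\le6$ only the first bubble can be free.

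\begin{lem}\label{law}
We have $\alpha_j+\ve\av{u^{q+1}}{R_j}\lesssim I_j+\sigma_j$. Moreover:
\begin{enumerate}[\rm(i)]
\item If the $j$th bubble is locked, then the absorption is strong and
\[
{\sf B}\alpha_j\ell_j^\beta\sim{\sf C}\sigma_jg_j\ell_j^m.
\]
In particular $g_j\ell_j^{m\theta}$ is constant.
\item If it is free and $n\ge4$, let $\bar\sigma=\lim\sigma_j/I_j$ and $\bar\alpha=\lim\alpha_j/I_j$. Then
\begin{equation}\label{ode}
\ell_j\dot\ell_j={\sf C}\bar\sigma g_j\ell_j^m-{\sf B}\bar\alpha\ell_j^\beta,\qquad P(R_j,\cdot)/I_j\to-\ell_j\dot\ell_j.
\end{equation}
If $j=1$ and $\gamma>0$, then $\bar\sigma=0$.
\item If it is free and $n=3$, then $j=1$ and $\gamma>0$. The function $Y=rh$ satisfies
\[
Y_\tau=Y_{rr},\qquad Y|_{r=0}=c_Q\gamma\ell_1^{1/2},\qquad\frac{Y_r}Y\Big|_{r=0}=\frac{2{\sf B}}3\Bigl(\lim\frac{\alpha_1}{\la_1}\Bigr)\ell_1^{\beta-1}.
\]
Thus $Y_r=eY^{-\theta}$ at $r=0$ for a constant $e\ge0$, and $e=0$ in the weak case.
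\end{enumerate}
\end{lem}
\begin{proof}
Lemma \ref{dec}(i) gives $\av{u^2}{R_j}\lesssim I_j$. Hence $|P(R_j)|\lesssim I_j$. Also $|H(R_j)|\lesssim\sigma_j$, and if $R_j\to0$, then Lemma \ref{dec}(iv) gives $H(R_j)\sim-{\sf C}\sigma_jg_j\ell_j^m$.

In the strong case, dominated convergence yields
\[
\tfrac{\beta\ve}{q+1}\av{u^{q+1}}{R_j}\sim{\sf B}\alpha_j\ell_j^\beta.
\]
Here the bound $u\lesssim r^{-m}$ controls the region $r\ll\la_j$. In the weak case this term is $o(I_j+\sigma_j)$. For $q=1$ that is clear. For $q<p-1$, choose $q'\in(q,p-1)$ with $Q\in L^{q'+1}$. By (A3), the term is $O((L\la_j)^{m(p-q')})$, whereas $\sigma_j\gtrsim(L\la_j)^m$. The first assertion and (i) now follow from \eqref{poh}.

In case (ii), either $R_j\to0$, or $\sigma_j\ll I_j$ by \eqref{sizes}. So $-P(R_j)/I_j$ converges to the right side of the ODE in \eqref{ode}. It also converges to $\ell_j\dot\ell_j$ in distributions. For $n\ge5$ this follows from Lemma \ref{dec}(ii), since after rescaling $u_\tau$ converges weakly and $\Lambda u$ strongly. For $n=4$ only the region $\la_j\ll r\ll R_j$ contributes. There $u/Q_{\la_j}\to\ell_j$ and $\Lambda u/Q_{\la_j}\to-\ell_j$, and hence $u_\tau/Q_{\la_j}\rightharpoonup\dot\ell_j$.

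In case (iii), $R_j\asymp1$, so $j=1$ and $b^2\asymp\la_1$. By (A1), $Y_{rr}$ is bounded near $r=0$. For fixed small $r$ we have $|P(r)|\lesssim rb^2$ and $H(r)/b^2\to\frac12(rY_r-Y)Y_r$. Divide \eqref{poh} by $b^2$, pass to the limit, and let $r\to0$.
\end{proof}

\section{In the inner region}\label{inner}
\begin{prop}\label{PH}
Let $u_\nu$ be positive radial solutions of \eqref{eq} for $|t-t_\nu|\le d_\nu^2$, where $d_\nu\to0$. Assume that \eqref{morrey} holds with a uniform constant, and that in $B_{d_\nu}\times\{|t-t_\nu|\le d_\nu^2\}$:
\begin{enumerate}[\rm(a)]
\item $\iint(\pa_tu_\nu)^2\to0$;
\item $\pa_ru_\nu\le Cu_\nu/d_\nu$, and $u_\nu\ge c>0$ if the absorption is weak;
\item $u_\nu(0,\cdot)$ is nondecreasing, or it is nonincreasing and varies by at most a factor $2$.
\end{enumerate}
Then there is $c>0$ such that, for large $\nu$,
\[
|\pa_tu_\nu|\le(cd_\nu)^{-2}u_\nu\qquad\text{for }r\le cd_\nu,\quad|t-t_\nu|\le d_\nu^2/2.
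\]
\end{prop}

\subsection{Choice of the time scale}
Let $\mathcal L(t)$ be the largest $L\le d_\nu$ such that $|\pa_tu_\nu|\le L^{-2}u_\nu$ in $B_L$ at time $t$. It is locally bounded below. If the proposition fails, there are times $t'$ with $|t'-t_\nu|\le d_\nu^2/2$ and $N_\nu=d_\nu/\mathcal L(t')\to\infty$.

Keep $N_\nu$ fixed. Whenever some $t$ with $|t-t'|\le N_\nu\mathcal L(t')^2$ has $\mathcal L(t)<\mathcal L(t')/2$, replace $t'$ by $t$. This process stops after a total displacement $o(d_\nu^2)$. Rescale around the final $t'$ with $L=\mathcal L(t')/4$. Then (A1)--(A3) hold with $\tau_*=\infty$, and
\begin{equation}\label{sat}
|u_\tau|\le u\ \text{ in }B_2,\qquad\max_{r\le4}\frac{|u_\tau|}u\Big|_{\tau=0}=\frac1{16}.
\end{equation}
We shall reach a contradiction by proving that $u_\tau/u\to0$ uniformly in $r\le4$.

\subsection{The limit is stationary}
\begin{lem}\label{stat}
All $\ell_j$ equal $1$, and $h_\tau=0$.
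\end{lem}
\begin{proof}
If $b_\infty>0$, then $h_\tau=0$ by (a). If $b_\infty=0$, we have \eqref{rep}. In either case $g_1$ is constant, and it suffices to treat the $\ell_j$. By (c), $\ell_k$ is monotone and is bounded for $\tau\ge0$. For $n\le6$ the same holds for $\ell_1$, because $\ell_k$ is a positive power of $\ell_1$ by Lemma \ref{law}(i).

We argue by induction on $j$, so that $g_j$ is constant. If the bubble is locked, $\ell_j$ is constant. Let it be free, with $n\ge4$. Then $\ell_j$ is a positive solution on $\R$ of the autonomous equation \eqref{ode}. A decreasing solution would satisfy $\dot\ell_j\le-c\ell_j^{\beta-1}$ for $\tau\ge0$ with $\beta<2$, and would vanish in finite time. An increasing solution would satisfy $\dot\ell_j\ge c\ell_j^{m-1}$ for $\tau\ge0$. For $n\ge7$ it would blow up in finite time. For $n\le6$ we have $j=1$, and $\ell_1$ would be unbounded. So $\ell_j$ is constant.

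Finally let the bubble be free, with $n=3$. By \eqref{rep}, $Y-h_\infty r$ is the caloric extension to the half line of the monotone function $Y(0,\cdot)$. So $Y$ is monotone in $\tau$ and tends to $h_\infty r+Y(0,\infty)$ as $\tau\to\infty$. The convergence is in $C^1[0,1]$ by \eqref{sat}, and hence $Y_r(0,\tau)\to h_\infty$.

Suppose that $Y(0,\cdot)$ is nonincreasing. Then $Y$ is concave in $r$ and $Y\ge h_\infty r$, so $Y_r\ge h_\infty$. On the other hand $Y_r(0,\cdot)=eY(0,\cdot)^{-\theta}$ is nondecreasing, so it is at most $h_\infty$. By concavity $Y_r\equiv h_\infty$, and thus $Y_\tau=0$. If $Y(0,\cdot)$ is nondecreasing, then $Y$ is convex and $Y\le h_\infty r+Y(0,\infty)$, and the same argument applies with the inequalities reversed.
\end{proof}

\subsection{Strong convergence of the time derivative}
Let $\psi=u_\tau$. It solves
\[
\psi_\tau=\mathcal H\psi,\qquad\mathcal H=\Delta+pu^{p-1}-\ve qu^{q-1}.
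\]
Interior estimates give $|\psi|+r|\psi_r|+r^2|\psi_{rr}|\lesssim u$ in $B_1$. Lemma \ref{stat} gives $\psi/u\to0$ away from $r=0$. Inside the bubbles it gives only weak convergence in $\tau$, and we must exclude rapid oscillations.

\medskip\noindent\emph{Step 1: the shape of $\psi$ on a bubble.}
Let $\tau_\nu$ be bounded. Any limit $Z(y,s)$ of $\la_j^m\psi(\la_jy,\tau_\nu+\la_j^2s)$ satisfies
\[
Z_s=\Delta Z+pQ^{p-1}Z,\qquad|Z|\le Q\qquad\text{in }\R^n\times\R,
\]
the singularity at $y=0$ being removable. Then $|Z_s|\lesssim(1+|y|)^{-n}$, so $Z_s$ is an entire solution which is bounded in $L^2$. By the spectral theorem it is independent of $s$. It vanishes, since $Z$ is bounded. So $Z$ is a regular radial stationary solution, that is, a multiple of $\Lambda Q$. Define $\omega_j(\tau)=\la_j^m\psi(\la_j,\tau)/\Lambda Q(1)$. We conclude that, for every fixed $K$,
\begin{equation}\label{core}
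\psi=\omega_j\Lambda Q_{\la_j}+o(u)\qquad\text{on }D_j=\{\la_j/K\le r\le K\la_j\}.
\end{equation}

\medskip\noindent\emph{Step 2: a representation formula.}
Cut off $\psi$ near $r=1$ and apply Duhamel's formula on $[\tau-1,\tau]$. We have $|\psi|\lesssim br^{-2m}$, and $\psi/b\to0$ away from $r=0$. So the initial and cutoff terms are $o(b)$.

We bound the source terms by Newtonian potentials. Since $u^q\le u+u^p$, the absorption contributes $O(\ve u)$. Next,
\[
u^{p-1}|\psi|\lesssim\frac{|\psi|}u\Bigl(b^p+\sum_iQ_{\la_i}^p\Bigr).
\]
The term with $b^p$ contributes $o(b)$. The potential of $Q_{\la_i}^p$ is $Q_{\la_i}$, and the part of it generated outside $D_i$ is at most $\eta_KQ_{\la_i}$, where $\eta_K\to0$ as $K\to\infty$. Therefore, in $B_{1/2}$,
\begin{equation}\label{duh}
\psi=\sum_i\int_0^1\!\!\int_{D_i}G(x-y,s)(pu^{p-1}\psi)(y,\tau-s)\,dyds+O((\eta_K+o(1))u).
\end{equation}
The $i$th term is $O(Q_{\la_i})$, and by \eqref{core} it is $o(Q_{\la_i})$ if $\omega_i\to0$. Thus it remains to prove that every $\omega_j$ tends to $0$.

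Assume inductively that $\omega_i\to0$ for $i<j$, and write $\la,R,\omega$ for $\la_j,R_j,\omega_j$. For $r\ge\la$, all terms in \eqref{duh} with $i\ne j$ are $o(u)$. Since $\int pQ^{p-1}\Lambda Q=-m\int Q^p$, we obtain
\begin{equation}\label{tail}
\psi(r,\tau)=-mc_Q\la^mr^{-2m}\int_0^{r^{-2}}\pi(s)\,\omega(\tau-r^2s)\,ds+o(u)\qquad(\la\ll r\ll1).
\end{equation}
Here $\pi$ is the probability density on $(0,\infty)$ proportional to $s^{-n/2}e^{-1/(4s)}$.

\medskip\noindent\emph{Step 3: we show that}
\begin{equation}\label{Psmall}
P(\eta R,\tau)=o(I_j)\qquad\text{for each fixed }\eta\in(0,1].
\end{equation}
For $n\ge4$ it suffices to take $\eta=1$, since the annulus $\eta R<r<R$ contributes $o(I_j)$. For $n=3$ it suffices, by dominated convergence, to show $\psi=o(u)$ for $r\asymp R$. If the bubble is free, both statements follow from Lemmas \ref{law} and \ref{stat}.

Let the bubble be locked. Fix any bounded sequence $\tau_\nu$, and use the time $s=(\tau-\tau_\nu)\sigma_j/I_j$. Let $\bar\omega\in L^\infty(\R)$ be a weak-$*$ limit of $\omega$ as a function of $s$. Differentiation of \eqref{poh} gives
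\begin{equation}\label{dpoh}
P_\tau=H_\tau+\beta\ve\av{u^q\psi}r.
\end{equation}
For $r\asymp R$, both terms on the right are $O(\sigma_j)$. By \eqref{core}, Lemma \ref{law}(i) and $\av{Q^q\Lambda Q}\infty=-{\sf B}$, the last term divided by $\sigma_j$ converges weakly to $-\beta{\sf C}g_j\bar\omega$.

Suppose $n\ge4$. Then $R^2\ll I_j/\sigma_j$, so for $r\lesssim R$ the integral in \eqref{tail} converges weakly to $\bar\omega$. It follows that
\[
P(R)/I_j\rightharpoonup\bar\omega,\qquad H_\tau(R)/\sigma_j\rightharpoonup m{\sf C}g_j\bar\omega.
\]
Hence $\bar\omega'=(m-\beta){\sf C}g_j\bar\omega$, and boundedness forces $\bar\omega=0$. By \eqref{dpoh}, $P(R)/I_j$ is uniformly Lipschitz in $s$. So it tends to $0$ at $s=0$.

Suppose $n=3$. We now use the equivalent time $s=(\tau-\tau_\nu)/R^2$. We have $ru(Rr,\tau)/b_j\to c_Q+g_jr$. The function $r\psi(Rr,\tau)/b_j$ converges smoothly for $r>0$ to a solution $Z$ of $Z_s=Z_{rr}$. By \eqref{tail}, $Z$ is bounded and has boundary value $-\frac12c_Q\bar\omega$. Moreover $|P(Rr)|\lesssim r\sigma_jR^2$, and
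\[
H_\tau(Rr)/\sigma_j\to\tfrac12\bigl(g_j(rZ_r-Z)-c_QZ_r\bigr).
\]
Mollify \eqref{dpoh} in $s$, pass to the limit, and let $r\to0$. Since ${\sf C}=c_Q/2$ and $2\beta=1-\theta$, the mollified $Z$ satisfies
\[
Z_r+cZ=0\quad\text{at }r=0,\qquad c=\theta g_j/c_Q>0.
\]
Thus $Z_r+cZ$ is a bounded entire caloric function on the half line with zero boundary value, and it vanishes. Then $Z$ is a multiple of $e^{-cr+c^2s}$, so $Z=0$. As $\tau_\nu$ was arbitrary, \eqref{Psmall} follows.

\medskip\noindent\emph{Step 4: $\omega\to0$.}
For $n\ge5$, \eqref{core} gives $P(R)/I_j=\omega+o(1)$, and we are done. For $n=3,4$ we carry \eqref{Psmall} inward by a maximum principle for $P$.

Put $J(r,\tau)=\av{(\Lambda u)^2}r$ and $\mathcal D=J_r\pa_r(J_r^{-1}\pa_r)$. We have $\mathcal H\Lambda u=(\Lambda+2)\psi+\beta\ve u^q$. Integration by parts therefore gives, wherever $\Lambda u\ne0$,
\begin{equation}\label{Peq}
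P_\tau-\mathcal DP=r^n\psi^2+\beta\ve\av{u^q\psi}r.
\end{equation}
Consider $K\la\le r\le R':=\eta R$, with $K$ large and $\eta$ small. The constants below do not depend on $K$ or $\eta$. By Lemma \ref{dec}, in this range $-\Lambda u\asymp u\asymp Q_\la$, and $rJ_{rr}/J_r$ is close to $3-n$. Also $J\asymp\la r$ if $n=3$, and $J\asymp\la^2\log(r/\la)$ if $n=4$. Hence $|P|+|J_\tau|+r^n\psi^2\lesssim J$, $J/r\gtrsim I_j/R$, and
\[
-\mathcal D\Bigl(\bigl(2-\tfrac r{R'}\bigr)J\Bigr)=\frac1{R'}\Bigl(2J_r-\frac{JJ_{rr}}{J_r}\Bigr)\ge\frac{cJ}{rR'}\ge\frac{cJ}{\eta^2}.
\]
By Lemma \ref{law} and \eqref{sizes}, the right side of \eqref{Peq} is
\[
O(J+I_j/R^2)=O(\eta J/(rR')).
\]
Fix $\tau_0$, a large $C_1$ and a small $c_1$, and put
\[
\Psi=C_1\bigl(\eta+e^{-c_1(\tau-\tau_0)/\eta^2}\bigr)\bigl(2-\tfrac r{R'}\bigr)J+\eta\la^2.
\]
Then $(\pa_\tau-\mathcal D)(\Psi\pm P)>0$ on $[\tau_0,\tau_0+1]$. Moreover $\Psi>|P|$ at $\tau=\tau_0$, and also at $r=R'$ by \eqref{Psmall}.

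At $r=K\la$ let $\mathcal B=1-(J/J_r)\pa_r$. There $\mathcal BP=o(\la^2)$ by \eqref{core}, whereas $\mathcal B\Psi\ge\eta\la^2$. So $\Psi\pm P$ cannot first vanish at $r=K\la$. We conclude that $|P|\le\Psi$. Evaluating at $r=K\la$, we find
\[
\limsup|\omega(\tau_0+1)|\lesssim\eta+e^{-c_1/\eta^2},
\]
locally uniformly in $\tau_0$. Let $\eta\to0$. This completes the induction and contradicts \eqref{sat}. Proposition \ref{PH} is proved.\qed

\section{In the selfsimilar region}\label{ss}
In this section we prove Theorem \ref{T1}.

\subsection{The tower}
Let $t_\nu\to T$ and $d_\nu\ll\sqrt{T-t_\nu}$. By \eqref{diss} and Lemma \ref{mono}, Proposition \ref{PH} applies. Here we note that if $u(0,t)$ decreases, it has a positive limit. Since $d_\nu/\sqrt{T-t_\nu}$ may tend to zero arbitrarily slowly, \eqref{harnack} holds for some small $K=c$.

It then holds for every $K$. To see this, rescale so that $t=0$ and $T=1$. On the time interval $[-1,0]$ we have $u(c/2,\cdot)\asymp\mu:=u(c/2,0)$. By Lemma \ref{mono}(ii), $u\lesssim\mu$ for $c/2\le r\le K+1$. The potential is bounded for $r\ge c/4$. So interior estimates give $|u_t|\lesssim\mu$, and the parabolic Harnack inequality gives $u\gtrsim\mu$, for $c\le r\le K$ at time $0$.

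Thus Section \ref{form} applies along \emph{every} sequence $t_\nu\to T$, with $L=\sqrt{T-t_\nu}$ and $\tau_*=1$. By Lemmas \ref{univ}, \ref{energy} and (K1),
\[
b_\infty h=\iota\kappa(1-\tau)^{-m/2},\qquad\iota\in\{0,1\}.
\]
The value $\iota$ does not depend on the sequence, because $(T-t)^{m/2}b(t)$ is continuous. This proves (i).

Let $V=\max r^mQ$, and choose $c_0$ with $\kappa c_0^m<V/4$. Consider the local maxima of $r^mu(r,t)$ in $r<c_0\sqrt{T-t}$ whose value exceeds $V/2$. Along any sequence there is exactly one for each bubble. It is nondegenerate, its value tends to $V$, and its position is $o(\sqrt{T-t})$. So the number $k$ of these maxima is constant for $t$ near $T$, and their positions $\sqrt{n(n-2)}\,\la_j(t)$ are continuous.

Lemma \ref{dec} gives the expansion in (iii). Indeed, $h$ is constant in $x$ if $\gamma=0$, and $b$ is negligible in that expansion if $\gamma>0$. Together with Lemma \ref{univ}, it also shows that the blowup is of type I if $k=0$, and that $\|u(t)\|_\infty\sim M_k\gg(T-t)^{-m/2}$ if $k\ge1$. From now on $k\ge1$.

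\subsection{The order of the first scale}
We regard the scales as functions of $s=-\log(T-t)$. The following observation will be used twice:
\begin{equation}\label{obs}
\text{if the first bubble is free and }\alpha_1\ll I_1,\text{ then }\ell_1\text{ is nondecreasing.}
\end{equation}
For $n\ge4$ this follows from \eqref{ode}. For $n=3$ we have $e=0$. The even extension of $Y$ is then caloric, and it is constant by (A2) and (K3).

In the weak case \eqref{obs} applies along every sequence. So $\la_1(s+1)\ge e^{-1/4}\la_1(s)$ for all large $s$, which contradicts $\la_1\ll e^{-s/2}$. This proves (ii).

Let the absorption be strong. If $n\le5$ and $\iota=1$, then $b_\infty>0$ and the first bubble is locked. Lemma \ref{law}(i) gives the first line of (iv). We exclude this case from now on, and define
\[
X(s)=\frac{\la_1(s)^\beta}{\mathcal I(e^{s/2}\la_1(s))},\qquad\mathcal I(\mu)=\av{(\Lambda Q_\mu)^2}1\sim
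\begin{cases}\frac34\mu&(n=3),\\64\mu^2|\log\mu|&(n=4),\\{\sf A}\mu^2&(n\ge5).\end{cases}
\]
In the notation of Section \ref{form}, $X(s_\nu)=\alpha_1/\mathcal I(\la_1)$. The difference $\mathcal I(\la_1)-I_1\ge0$ is $O(\sigma_1)$, and it is $o(\sigma_1)$ if $R_1\to0$. Hence $X(s_\nu)\to\infty$ if the bubble is locked. If it is free, then $X(s_\nu)$ is bounded and $\mathcal I(\la_1)\asymp I_1$, with $\mathcal I(\la_1)\sim I_1$ for $n\ge4$. Finally, with $1-\tau=e^{-s}$,
\begin{equation}\label{Xratio}
\frac{X(s_\nu+s)}{X(s_\nu)}\to\begin{cases}e^{-s/2}\ell_1(\tau)^{\beta-1}&(n=3),\\e^{-s}\ell_1(\tau)^{\beta-2}&(n\ge4).\end{cases}
\end{equation}

\begin{lem}\label{order}
$X(s)\asymp1$ as $s\to\infty$.
\end{lem}
\begin{proof}
For $n\ge6$ the first bubble is always free, so $X$ is bounded. Let $n\le5$, so that $\iota=0$. If $X(s_\nu)\to\infty$, the bubble is locked and $\gamma=0$. Then $h$ is constant, and $\ell_1\equiv1$. By \eqref{Xratio}, there is $C$ such that for large $s$, $X(s)\ge C$ implies $X(s+1)\le X(s)$. By \eqref{Xratio} again, $X$ changes by a bounded factor on unit intervals. So $X$ is bounded.

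By \eqref{obs} and \eqref{Xratio}, there is $c>0$ such that for large $s$, $X(s)\le c$ implies both $X(s+1)\le X(s)$ and $\la_1(s+1)\ge e^{-1/4}\la_1(s)$. If this happened once, iteration would contradict $\la_1\ll e^{-s/2}$.
\end{proof}

All bubbles with $j\ge2$ are locked. For $n\le6$ this is known in all cases. For $n\ge7$ it follows from $\alpha_j/I_j\gg\alpha_1/I_1\asymp1$. In the original variables Lemma \ref{law}(i) reads ${\sf K}M_j^\theta\sim M_{j-1}$, which completes (iii).

\subsection{The constants}
By Lemma \ref{order}, the first bubble is free along every sequence. Let $\bar X$ be a limit of $X(s_\nu+\cdot)$. It is bounded above and below on $\R$.

Let $n\ge4$. We claim that ${\sf C}\bar\sigma g_1={\sf d}/(1-\tau)$ in \eqref{ode}. For $n\ge7$, and for $n=6$ with $\iota=0$, clearly $\bar\sigma=0$. For $n=6$ with $\iota=1$ the claim follows from $\kappa=1$ and ${\sf C}/{\sf A}=5/4$. For $n=4,5$, suppose $\bar\sigma>0$. Then $\gamma=0$ and $g_1\equiv1$, so $\dot\ell_1>0$ whenever $\ell_1$ is large. This is impossible, since $\ell_1\asymp(1-\tau)^{1/(2-\beta)}$ as $\tau\to-\infty$. The claim is proved, and it gives
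\[
\bar X'=\bar X\bigl((2-\beta)({\sf B}\bar X-{\sf d})-1\bigr).
\]
The only solution bounded above and below on $\R$ is ${\sf B}\bar X\equiv{\sf d}+(2-\beta)^{-1}$. Since $2-\beta=m(q-1)$, this is the last line of (iv) for $n\ge5$. For $n=4$ we use in addition
\[
{\sf B}=\frac{32(3-q)}{q(q^2-1)},\qquad\log\frac{\sqrt{T-t}}{\la_1}\sim\frac{3-q}{2(q-1)}|\log(T-t)|.
\]

Let $n=3$. By \eqref{Xratio}, $Y(0,\tau)\asymp(1-\tau)^{\sf a}$ on $(-\infty,1)$, and ${\sf a}<\frac12$. Since $\gamma>0$ along every sequence, $b(t)\lesssim(\la_1(t)/(T-t))^{1/2}$ near $T$. Hence $h(\sqrt{1-\tau},\tau)\lesssim(1-\tau)^{{\sf a}-1/2}$, so $h_\infty=0$. Put
\[
\mathcal Y(y,s)=(1-\tau)^{-\sf a}Y(y\sqrt{1-\tau},\tau).
\]
By \eqref{rep}, $\mathcal Y\asymp(1+y)^{2{\sf a}}$ uniformly in $s\in\R$. It solves
\[
\mathcal Y_s=\mathcal Y_{yy}-\tfrac y2\mathcal Y_y+{\sf a}\mathcal Y,\qquad\mathcal Y_y(0,s)=e\,\mathcal Y(0,s)^{-\theta},
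\]
with the constant $e>0$ of Lemma \ref{law}(iii). This is the boundary quenching problem of \cite{FL}. The orbit is precompact by parabolic regularity, and
\[
\frac12\int_0^\infty(\mathcal Y_y^2-{\sf a}\mathcal Y^2)\exp(-y^2/4)\,dy+\frac e{1-\theta}\mathcal Y(0,s)^{1-\theta}
\]
is a strict Lyapunov functional.

The polynomially bounded solutions of the stationary ODE form a line. The boundary condition selects at most one positive element of this line. So the limits at $s=\pm\infty$ agree, and $\mathcal Y$ is stationary. Thus $Y(0,\tau)=c(1-\tau)^{\sf a}$. From Lemma \ref{law}(iii) and \eqref{rep} we get
\[
\frac{\sf B}2\bar X(0)=\frac{Y_r}Y(0,0)=\int_0^\infty\frac{(1+s)^{\sf a}-1}{2\sqrt\pi\,s^{3/2}}\,ds=\frac{{\sf a}\,\Gamma(\frac12-{\sf a})}{\Gamma(1-{\sf a})}.
\]
This is the second line of (iv). Theorem \ref{T1} is proved.\qed

\section{Construction of bubble towers}\label{constr}
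Throughout this section the absorption is strong.

\subsection{Steady states}
Let $U_a$ be the radial solution of $\Delta U+f(U)=0$ with $U_a(0)=a>0$.
\begin{lem}\label{steady}
Each $U_a$ has a positive infimum on $\R^n$, and $U_a\le Cr^{-m}$ for $r\le1$, uniformly in $a$. Along a sequence $a\to\infty$ the following hold.
\begin{enumerate}[\rm(i)]
\item $U_a\ge c>0$ on $\R^n$, and $U_a>1$ on $[0,\rho_0]$ for a fixed $\rho_0\in(0,1]$.
\item $U_a\to U_\infty$ in $C^2_{\rm loc}(0,\infty)$. There are $\mu_i\to0$ with $\mu_{i+1}\asymp\mu_i^{1/\theta}$ such that
\[
U_\infty=Q_{\mu_{i+1}}+Q_{\mu_i}+o(U_\infty)\qquad\text{on }[\mu_{i+1},\mu_i].
\]
The remainder stays $o(U_\infty)$ after an application of $r\pa_r$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{poh}, $H=-\frac\beta{q+1}\av{U_a^{q+1}}r<0$, so $U_a$ never vanishes. In terms of $v=r^mU_a$ and $\xi=\log r$,
\[
H=\tfrac12(v'^2-m^2v^2)+\tfrac1{p+1}v^{p+1}-\tfrac1{q+1}r^\beta v^{q+1}.
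\]
Hence $v\le C$ and $|H|\le Cr^\beta$ for $r\le1$. Every limit of translates of $v$ toward $\xi=-\infty$ therefore has zero Hamiltonian, and is $0$ or a bubble. So \eqref{neck} applies on the necks.

Let $\mu\to0$ be the scale of any such bubble, for example $\mu=a^{-1/m}$. On the next neck $U_a\asymp Q_\mu+b$. Here $b=\tilde\mu^{-m}$ if the neck ends at a bubble of scale $\tilde\mu\to0$, and $b$ is bounded otherwise. As in Lemma \ref{law}, \eqref{poh} gives first $b\mu^m\gtrsim\mu^\beta$ and then $b\mu^m\asymp\mu^\beta$. So the first alternative holds, with $\tilde\mu\asymp\mu^\theta$. The chain of bubbles thus continues from $a^{-1/m}$ up to a fixed radius. This gives (ii) and the second part of (i).

Let $U$ be $U_a$ or $U_\infty$. The function $\mathcal E=\frac12U_r^2+F(U)$ is nonincreasing in $r$. Suppose that $\mathcal E\ge0$ everywhere. Then $mr^{n-1}UU_r\le H\le-c$ for $r\ge1$, so $U$ decreases and $U\gtrsim r^{-m}$. Its limit is a zero of $f$ at which $F\ge0$, that is, $0$. Then $U_r^2\ge-2F(U)\gtrsim U^{q+1}$ for large $r$. This gives $U\lesssim r^{-2/(q-1)}\ll r^{-m}$, a contradiction.

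So $\mathcal E$ becomes negative, and $U$ is bounded below from then on. Applied to $U_\infty$, this also gives a uniform lower bound for $U_a$ along the sequence.
\end{proof}

\subsection{A class of initial data}\label{family}
Put $\phi_{c,\rho}=c\rho^{-m}(1-r^2/\rho^2)_+$.
\begin{lem}\label{barrier}
There is $K_0$ with the following property. If $\rho\le1$ and $u(\cdot,t_0)\ge\phi_{K_0,\rho}$, then $u(\rho/2,t)>U_a(\rho/2)$ for all $a$ and all $t\ge t_0$ in the existence interval.
\end{lem}
\begin{proof}
Let $\varphi=(1-r^2)_+^2$. Then $\Delta\varphi=4(n+2)r^2-4n$ in $B_1$, which is positive near $r=1$. Also $f(u)\ge\frac12u^p-Cu$. So for large $K_0$, $K_0\rho^{-m}\varphi(r/\rho)$ is a stationary subsolution. Now use $U_a\le Cr^{-m}$.
\end{proof}

\begin{lem}\label{class}
Fix $N$ and $C_0$. Let $u_0$ be the maximum of at most $N$ functions $\phi_{c,\rho}$ with $0<c\le C_0$ and $0<\rho\le1$. The solution is radially nonincreasing. With $M(t)=u(0,t)$, the following hold uniformly in $u_0$.
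\begin{enumerate}[\rm(i)]
\item $M$ has a bounded number of critical points.
\item $u\le C(e^t/r^2)^{1/(q-1)}$.
\item $\min_JM\le C(\delta)$ for every closed interval $J$ of length $\delta>0$ on which $u$ exists.
\item For each $\epsilon>0$ there is $T_\epsilon$ such that $\min_{[0,T_\epsilon]}M<\epsilon$ whenever $u$ exists on $[0,T_\epsilon]$.
\end{enumerate}
\end{lem}
\begin{proof}
The data are bounded in $\dot H^1\cap L^{q+1}$, so \eqref{morrey} holds uniformly.

(i) The initial trace of $u_t$ is the measure $\Delta u_0+f(u_0)$. It has boundedly many corner terms. On each smooth piece $\Delta u_0$ is constant, $u_0$ is monotone and $f$ is unimodal, so there are at most two sign changes. Approximating this measure by continuous functions, we see that $u_t$ has boundedly many sign changes. By (K4), each zero of $u_t(0,\cdot)$ removes at least one.

(ii) We use the method of Friedman and McLeod \cite{FM}. Let $\zeta=\zeta_0e^{-t}$ and $g=u_r/r+\zeta u^q$. For a uniform small $\zeta_0$, we have $g\le0$ initially. With $\Delta_{n+2}$ the radial Laplacian in dimension $n+2$,
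\[
g_t-\Delta_{n+2}g-(f'(u)-2q\zeta u^{q-1})g\le\zeta u^q\bigl(2q\zeta u^{q-1}-1-(p-q)u^{p-1}\bigr)\le0.
\]
So $g\le0$, and we integrate in $r$.

(iii) Suppose that $\min_{J}M\to\infty$ along a sequence. Shrinking $J$ by a fixed factor, we may assume that $M$ is monotone on $J$ and that $u$ exists for a fixed time beyond $J$. The intervals $J\cap\{2^i\le M<2^{i+1}\}$ cover $J$, and only large $i$ occur. So one of them has length greater than $i^{-2}$, where $i\to\infty$.

Divide a piece of length $i^{-2}$ into $i$ equal parts. By \eqref{morrey}, on one part $\iint_{B_{1/i}}u_t^2\le C/i$. Proposition \ref{PH} applies to this part, with $2d^2=i^{-3}$. Hence Section \ref{form} applies with $L=d/i$ and $\tau_*=\infty$.

Since $M\ge2^i$, we have $k\ge1$, and $\la_k$ is smaller than every power of $L$. Suppose that $\la_j$ has this property. Then $\alpha_j/I_j\to\infty$, so the $j$th bubble is locked and $b_j\asymp L^\beta\la_j^{-m\theta}$. Since $b_1$ is bounded, it follows that $j\ge2$ and that $\la_{j-1}$ has the same property. After $k$ steps we reach a contradiction.

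(iv) Consider a sequence of solutions whose existence times tend to infinity. Apply \eqref{morrey} with $t=0$ and $d\to\infty$. We find time intervals of length $2$ on which $\iint_{B_d}u_t^2\to0$ and $\iint_{B_d}u^{p+1}\le C$. By (iii), $M$ is bounded at some time in the first half, and hence for a fixed time afterwards. There $u$ converges to a steady state in $L^{p+1}(\R^n)$. By Lemma \ref{steady}, this steady state is $0$.
\end{proof}

Let $u$ be a radially nonincreasing blowup solution. Then $(k,\iota)\ne(0,0)$, by Lemmas \ref{small} and \ref{dec}.

We can now prove Remark \ref{thr}. A solution decays as soon as $M<1$. So the values of $c$ that lead to decay form an open interval $(0,c^*)$, and $c^*\le K_0$ by Lemma \ref{barrier}. By Lemma \ref{class}(iv), the solution with $c=c^*$ is not global. It is a limit of global solutions, so Lemma \ref{univ} gives $u\le Cr^{-m}$ near $(0,T)$. Hence $\iota=0$ and $k\ge1$.

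\subsection{Topological argument}
Fix $N\ge2$, and let $N'$ be the even number in $\{N,N+1\}$. Let $a$ be large and belong to the sequence of Lemma \ref{steady}.

On $(0,\rho_0]$, the function $-U_a'/r=r^{-n}\av{f(U_a)}r$ is positive and strictly decreasing. So $U_a$ is a decreasing, strictly convex function of $r^2$ there. By a \emph{chord} we mean the function, affine in $r^2$, which agrees with $U_a$ at two given nodes. If the nodes coincide, it is the tangent.

Take $r_*=\mu_i$ with $i$ so large that the tangent at $r_*$ vanishes before $\rho_0$. The positive part of every chord with nodes in $[0,r_*]$ is then of the form $\phi_{c,\rho}$, with $\rho\le\rho_0$ and $c\le a$. Fix $r^\circ<r_*$ with $r_*^mU_\infty(r^\circ)>K_0$, and consider the simplex
\[
\Sigma=\{{\bf r}=(r_1,\dots,r_N):0\le r_1\le\dots\le r_N=r^\circ\}.
\]
If $N$ is odd, put $r_{N+1}=r_*$. Let $u_0$ be the maximum of $0$ and the chords with nodes $r_{2i-1},r_{2i}$, where $1\le i\le N'/2$. Then $u_0$ depends continuously on ${\bf r}$. The function $u_0-U_a$ vanishes exactly at the nodes, and it is positive exactly on the intervals $(r_{2i-1},r_{2i})$.

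Let $W=u-U_a$. It is negative for large $r$, locally uniformly in ${\bf r}$ and $t$. Let $t_*({\bf r})$ be the first time at which $W$ has fewer than $N'$ sign changes. Thus $t_*=0$ precisely on $\pa\Sigma$. By (K4), for $0<t<t_*$ the zeros of $W$ are simple and form continuous curves
\[
0<r_1(t)<\dots<r_{N'}(t)
\]
issuing from the nodes. During this time $M(t)<a$. By Lemma \ref{class}(iv), $t_*<\infty$, and the solution exists beyond $t_*$.

If $N$ is odd, the last chord has $c\ge K_0$ and $\rho\ge r_*$. By Lemma \ref{barrier}, the radius $\rho/2\ge r_*/2$ separates $r_N(t)$ from $r_{N+1}(t)$ up to and including time $t_*$.

\begin{lem}\label{top}
There is ${\bf r}\in\Sigma$ for which $r_N(t)\to0$ as $t\to t_*$.
\end{lem}
\begin{proof}
The function $t_*$ is continuous. It is lower semicontinuous because sign changes persist under perturbation. It is upper semicontinuous because, at suitable times just after $t_*$, $W$ has fewer than $N'$ zeros and all of them are simple.

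Next, the limits $\hat r_i=\lim_{t\to t_*}r_i(t)$ exist and are continuous on $\Sigma$, where we set $\hat r_i=r_i$ on $\pa\Sigma$. Indeed, fix ${\bf r}$ and enclose the finitely many zeros of $W(\cdot,t_*)$ in small disjoint intervals. For nearby data and times near $t_*$, all zeros lie in these intervals, so no curve passes from one to another. The interval that contains the $i$th curve is determined at a fixed, slightly earlier time, or at time $0$ if $t_*=0$. At that time the curve depends continuously on the data.

A sign change is lost at $t_*$. So $\hat r_1=0$, or $\hat r_i=\hat r_{i+1}$ for some $i<N$. If $\hat r_N$ never vanished, the map
\[
{\bf r}\mapsto\frac{r^\circ}{\hat r_N}(\hat r_1,\dots,\hat r_N)
\]
would be a retraction of $\Sigma$ onto $\pa\Sigma$. This contradicts Brouwer's theorem.
\end{proof}

Denote this solution by $u_a$ and its time $t_*$ by $T_a$. Then $u_a(0,T_a)=a$. Each chord with $2i\le N$ has $c<K_0$, since otherwise Lemma \ref{barrier} would keep $r_{2i}(t)$ away from $0$. The extra chord for odd $N$ has fixed nodes. Hence Lemma \ref{class} applies to $u_a$ \emph{uniformly in $a$}.

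\subsection{Passage to the limit}
By Lemmas \ref{class}(iv) and \ref{steady}(i), $T_a$ is bounded. Let $T_a\to T$.

We claim that $T>0$. The initial data converge, locally uniformly in $r>0$, to some $u_{0,\infty}\in L^{p+1}$. If $T=0$, Lemma \ref{class}(ii) gives $u_a(r,t)\to u_{0,\infty}(r)$ uniformly in $t\le T_a$, for each $r>0$. But the curve $r_N(t)$ crosses every radius in $(0,r^\circ)$. So $u_{0,\infty}=U_\infty$ there, which is impossible since $U_\infty\notin L^{p+1}(B_{r^\circ})$.

By Lemma \ref{class}(i), after extraction there is $t_1<T$ such that $u_a(0,\cdot)$ is monotone on each compact subinterval of $(t_1,T)$ for large $a$. By Lemma \ref{class}(iii), it is then bounded on each such subinterval. So $u_a$ converges on $(t_1,T)$ to a radially nonincreasing solution $u$, and $u(t)\in C_0$ by Lemma \ref{class}(ii). This solution blows up at $T$. Otherwise comparison with the ODE, started just before $T$, would bound $u_a(0,T_a)=a$.

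Let $(k,\iota)$ be the pair that Theorem \ref{T1} assigns to $u$. Since $N\ge2$ is arbitrary, the next lemma completes the proof of Theorem \ref{T2}.

\begin{lem}
$2k+\iota=N$.
\end{lem}
\begin{proof}
We shall find $\bar t<T$ and $\bar r<r_*/2$ with the following two properties for large $a$.
\begin{enumerate}[(a)]
\item $u_a(\cdot,\bar t)-U_a$ has exactly $2k+\iota$ zeros in $[0,\bar r]$.
\item $u_a(\bar r,t)\ne U_a(\bar r)$ for $\bar t\le t\le T_a$.
\end{enumerate}
The first $N$ zero curves end at the origin, so by (b) they lie below $\bar r$ at time $\bar t$. The remaining curve, if there is one, lies above $r_*/2$. Hence (a) gives $N=2k+\iota$.

\emph{Choice of $\bar t$.} If $k\ge1$, choose $t_\nu\to T$ with $\nu\le\mu_\nu/\la_1(t_\nu)\le\nu^2$. Both families of scales obey the same power law, and $\mu_\nu$ is doubly exponentially small. So at time $t_\nu$ they interlace:
\[
\mu_{\nu+k}\ll\la_k\ll\mu_{\nu+k-1}\ll\dots\ll\mu_{\nu+1}\ll\la_1\ll\mu_\nu\ll\sqrt{T-t_\nu}.
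\]
If $\iota=1$, we also require that
\begin{equation}\label{sep}
\min_i\bigl|\log(\sqrt{T-t_\nu}/\mu_i)\bigr|\to\infty.
\end{equation}
This is possible because $\la_1$ is comparable to a power of $T-t$. The admissible values of $\log(T-t_\nu)$ therefore contain intervals of diverging length. If $k=0$, then $\iota=1$ and we require only \eqref{sep}. We shall take $\bar t=t_\nu$ for a large fixed $\nu$.

Between consecutive scales $\la_j$ and $\mu_i$ in the chain, Lemmas \ref{dec} and \ref{steady} give
\[
u-U_\infty=Q_{\la_j}-Q_{\mu_i}+o(Q_{\la_j}+Q_{\mu_i}),
\]
and the same holds after applying $r\pa_r$. So there is exactly one zero there, and it is simple. For $r\le\mu_{\nu+k}$ we have $U_\infty\gg\|u\|_\infty$. Thus $u-U_\infty$ has exactly $2k$ zeros in $(0,\mu_\nu]$. Counts of this kind pass to $u_a-U_a$, by $C^1$ convergence in $r>0$ and the monotonicity of $U_a$ near $0$.

\emph{The case $\iota=0$.} Take $\bar r=\mu_\nu$, so that (a) holds. For $t\ge t_\nu$ with $T-t\ge\mu_\nu^2/4$, Lemma \ref{dec}(i) and monotonicity in $r$ give
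\[
u(\mu_\nu,t)\lesssim Q_{\la_1(t)}(\mu_\nu)+b(t)=o(\mu_\nu^{-m}).
\]
For later $t$ we have $u\le b(t)=o((T-t)^{-m/2})$ in $r\ge\mu_\nu/2$, and Lemma \ref{small} gives the same bound. On the other hand $U_\infty(\mu_\nu)\asymp\mu_\nu^{-m}$. By Lemma \ref{class}(ii), $u_a(\bar r,\cdot)$ is Lipschitz on $[\bar t,T_a]$ uniformly in $a$. Hence (b) holds.

\emph{The case $\iota=1$.} Take $2\bar r=K\sqrt{T-t_\nu}$, where $\kappa K^m>2K_0$. Then $u_a(\cdot,\bar t)\ge\phi_{K_0,2\bar r}$, and Lemma \ref{barrier} gives (b). On $[\mu_\nu,\bar r]$, or on $(0,\bar r]$ if $k=0$, we have
\[
u-U_\infty=b(t_\nu)-U_\infty+o(b(t_\nu)+U_\infty),
\]
again also after applying $r\pa_r$. By \eqref{sep}, $b(t_\nu)$ is not comparable to any height $\mu_i^{-m}$. So $rU_\infty'\sim-2mU_\infty$ wherever $U_\infty\asymp b(t_\nu)$. This interval therefore contains exactly one zero, and it is simple. Hence (a) holds.
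\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{A} S. Angenent, The zero set of a solution of a parabolic equation, J. Reine Angew. Math. 390 (1988).
\bibitem{BF} P. Brunovsk\'y, B. Fiedler, Connecting orbits in scalar reaction diffusion equations, Dynamics Reported 1 (1988).
\bibitem{Ca} J. Campos, ``Bubble-tower'' phenomena in a semilinear elliptic equation with mixed Sobolev growth, Nonlinear Anal. 68 (2008).
\bibitem{CP} X.-Y. Chen, P. Pol\'a\v cik, Asymptotic periodicity of positive solutions of reaction diffusion equations on a ball, J. Reine Angew. Math. 472 (1996).
\bibitem{DDM} M. del Pino, J. Dolbeault, M. Musso, ``Bubble-tower'' radial solutions in the slightly supercritical Brezis--Nirenberg problem, J. Differential Equations 193 (2003).
\bibitem{DMW5} M. del Pino, M. Musso, J. Wei, Type II blow-up in the 5-dimensional energy critical heat equation, Acta Math. Sin. 35 (2019).
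\bibitem{DMWt} M. del Pino, M. Musso, J. Wei, Existence and stability of infinite time bubble towers in the energy critical heat equation, Anal. PDE 14 (2021).
\bibitem{DMWZZ} M. del Pino, M. Musso, J. Wei, Q. Zhang, Y. Zhou, Type II finite time blow-up for the three dimensional energy critical heat equation, arXiv:2002.05765.
\bibitem{ESS} L. Escauriaza, G. Seregin, V. \v Sver\'ak, Backward uniqueness for parabolic equations, Arch. Ration. Mech. Anal. 169 (2003).
\bibitem{FL} M. Fila, H. A. Levine, Quenching on the boundary, Nonlinear Anal. 21 (1993).
\bibitem{FHV} S. Filippas, M. A. Herrero, J. J. L. Vel\'azquez, Fast blow-up mechanisms for sign-changing solutions of a semilinear parabolic equation with critical nonlinearity, Proc. R. Soc. Lond. A 456 (2000).
\bibitem{FM} A. Friedman, B. McLeod, Blow-up of positive solutions of semilinear heat equations, Indiana Univ. Math. J. 34 (1985).
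\bibitem{GK1} Y. Giga, R. V. Kohn, Asymptotically self-similar blow-up of semilinear heat equations, Comm. Pure Appl. Math. 38 (1985).
\bibitem{GK2} Y. Giga, R. V. Kohn, Characterizing blowup using similarity variables, Indiana Univ. Math. J. 36 (1987).
\bibitem{GK3} Y. Giga, R. V. Kohn, Nondegeneracy of blowup for semilinear heat equations, Comm. Pure Appl. Math. 42 (1989).
\bibitem{H6} J. Harada, A type II blowup for the six dimensional energy critical heat equation, Ann. PDE 6 (2020).
\bibitem{H} J. Harada, Existence of blowup solutions to the semilinear heat equation with double power nonlinearity, arXiv:2204.00169.
\bibitem{JK} U. Jeong, T. Kim, Classification for the 2-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in dimension 6, arXiv:2609.27683.
\bibitem{KM} K. Kim, F. Merle, On classification of global dynamics for energy-critical equivariant harmonic map heat flow and radial nonlinear heat equation, Comm. Pure Appl. Math. (2025).
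\bibitem{K} T. Kim, No bubble trees for the 1-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions, arXiv:2608.22447.
\bibitem{LMR} S. Le Coz, Y. Martel, P. Rapha\"el, Minimal mass blow up solutions for a double power nonlinear Schr\"odinger equation, Rev. Mat. Iberoam. 32 (2016).
\bibitem{Li} Y. Y. Li, Prescribing scalar curvature on $S^n$ and related problems, Part I, J. Differential Equations 120 (1995).
\bibitem{LZ} F. Lin, Q. S. Zhang, On ancient solutions of the heat equation, Comm. Pure Appl. Math. 72 (2019).
\bibitem{Ma} H. Matano, Blow-up in nonlinear heat equations with supercritical power nonlinearity, Contemp. Math. 446 (2007).
\bibitem{MM} H. Matano, F. Merle, On nonexistence of type II blowup for a supercritical nonlinear heat equation, Comm. Pure Appl. Math. 57 (2004).
\bibitem{MTZ} H. Miura, J. Takahashi, Y. Zhou, Type I blow-up and energy collapsing for the energy-critical nonlinear heat equation in higher dimensions, arXiv:2612.41244.
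\bibitem{Mi} N. Mizoguchi, Rate of type II blowup for a semilinear heat equation, Math. Ann. 339 (2007).
\bibitem{PQ} P. Pol\'a\v cik, P. Quittner, A Liouville-type theorem and the decay of radial solutions of a semilinear heat equation, Nonlinear Anal. 64 (2006).
\bibitem{PQS} P. Pol\'a\v cik, P. Quittner, Ph. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems. Part II: Parabolic equations, Indiana Univ. Math. J. 56 (2007).
\bibitem{S} R. Schweyer, Type II blow-up for the four dimensional energy critical semi linear heat equation, J. Funct. Anal. 263 (2012).
\bibitem{WW} K. Wang, J. Wei, Refined blowup analysis and nonexistence of Type II blowups for an energy critical nonlinear heat equation, arXiv:2101.07186.
\end{thebibliography}
\end{document}
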